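\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\swapnumbers

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{KB}{Katok-Burns theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cS{{\mathcal S}}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\e{\varepsilon}
\def\vr{\varphi}
\def\Om{\Omega}
\def\De{\Delta}
\def\hV{{\widehat V}}
\def\hW{{\widehat W}}
\def\tA{{\widetilde A}}
\def\tS{{\widetilde S}}
\def\sv{{\mathsf v}}
\def\sh{{\mathsf h}}
\DeclareMathOperator\inte{int}
\DeclareMathOperator\Cal{Cal}
\DeclareMathOperator\diag{diag}
\newcommand\step[1]{\medskip\noindent{\bf #1}}

\title[An ergodic Kupka-Smale map without elliptic points]
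{The 2-sphere has a smooth ergodic Kupka-Smale \\ diffeomorphism without elliptic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $C^\infty$ area preserving Bernoulli diffeomorphism of the
2-sphere whose periodic points are all hyperbolic and whose stable and
unstable manifolds are all transversal. Such diffeomorphisms exist on every
closed orientable surface.
\end{abstract}

\maketitle

Henri Poincar\'e~\cite{Po} expected every convex surface to carry a stable
closed geodesic. In low regularity, stable periodic motions are known to
appear after a perturbation. Sheldon Newhouse~\cite{N1} proved that a $C^1$
generic area preserving surface diffeomorphism is Anosov or has elliptic
periodic points. Gonzalo Contreras and Fernando Oliveira~\cite{CO} found an
elliptic closed geodesic for a $C^2$ dense set of metrics on $S^2$; see
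\cite{CM} for other surfaces. As far as we know, the $C^\infty$ versions are
open, even for diffeomorphisms of $S^2$.

Suppose that a $C^\infty$ open set of area preserving diffeomorphisms of $S^2$
had no elliptic points. A generic element of it would have only hyperbolic
periodic points, with transversal invariant manifolds, and these points would
be dense by the closing lemma of Asaoka and Irie~\cite{AI}. Maps of this kind
are studied by Le Calvez and Sambarino~\cite{LS}. It is natural to hope that
the topology of the sphere excludes them. The last part of \cite{CO} is such
an exclusion for geodesic flows, under the extra hypothesis that the closure
of the periodic orbits is \emph{uniformly} hyperbolic. We show that for
diffeomorphisms the hope is unfounded.

\begin{thmA}
There is a $C^\infty$ area preserving diffeomorphism $f$ of $S^2$ such that
\begin{itemize}
\item[(i)] every periodic point of $f$ is hyperbolic;
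\item[(ii)] $W^s(p)$ is transversal to $W^u(q)$ for all periodic points $p$, $q$;
\item[(iii)] with respect to the area, $f$ is Bernoulli and has non-zero
Lyapunov exponents.
\end{itemize}
In particular $f$ is topologically mixing and its periodic points are dense.
The same holds on every closed connected orientable surface.
\end{thmA}

The smooth Bernoulli maps of Katok~\cite{Ka1} and of Gerber and
Katok~\cite{GK} have degenerate fixed points, and Donnay's ergodic metric on
$S^2$~\cite{Do} has degenerate closed geodesics. Recently Shibata~\cite{Sh}
constructed area preserving maps of the disc satisfying (i), and
Wang~\cite{Wa} added (ii). Their maps are of class $C^1$, and they are not
transitive since they are rotations near the boundary. For dissipative maps,
smooth Kupka-Smale diffeomorphisms of $S^2$ without sinks or sources were
found by Gambaudo, van Strien and Tresser~\cite{GST}, using nested periodic
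discs. Conditions (ii) and (iii) forbid saddle connections and periodic discs,
and this is the main difficulty here.

We do not prove that (i) holds on a neighbourhood of $f$, and we do not
realize $f$ by a geodesic flow. Thus the $C^\infty$ density of elliptic orbits
is not decided. Theorem~A shows that, for diffeomorphisms, it can not be
deduced from transversality, density of periodic points and ergodicity.

By a \emph{form} we mean a continuous field $Q$ of quadratic forms on the
tangent planes. We say that $Q$ is \emph{increasing} for $f$ at $x$ if $Q$ is
indefinite at $x$ and at $f(x)$, and $f^*Q-Q$ is positive definite at $x$.
By Lewowicz~\cite{Le}, a map with an everywhere increasing form is Anosov, so
on the sphere there must be an exceptional set. We obtain one which contains
no periodic orbit.

\begin{thmB}
Let $g$ be an orientation preserving pseudo-Anosov map of a closed connected
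surface $M$. Assume that each singularity has one or three prongs and that $g$
preserves each separatrix. Let $U$ be a neighbourhood of the singularities.
Then there are a $C^\infty$ area preserving diffeomorphism $f$, equal to $g$
outside $U$, and a compact $f$-invariant set $K$ such that
\begin{itemize}
\item $K$ has zero area, connected complement and no periodic points;
\item there is a form on $M\setminus K$ which is increasing for $f$ at every point.
\end{itemize}
\end{thmB}

Here is the idea of the proof. A fixed prong can be unfolded into a smooth
flow with no equilibrium, or with two saddles. The time needed to cross the
unfolded region then has a critical point. This folds the unstable curves
along a whole fundamental domain, which is the usual source of persistent
tangencies~\cite{N2}. We replace the fold by a flat annulus with cone points,
and use homoclinic orbits of the prong to send these cone points back to each
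other. The prong is then replaced by four prongs of much larger period. Their
orbits travel along the homoclinic orbits, so no disc is trapped. The
structure around the new prongs does not depend on the old one, and the
operation can be repeated forever.

Each repetition changes a rescaled return map by a definite amount. To get a
smooth limit we write this change as a product of shears, and apply each shear
where the orbit of the rescaled domain is a long thin strip. The use of shears
on thin strips to prescribe a rescaled return map comes from Turaev~\cite{Tu}
and Berger and Turaev~\cite{BT}; see also the commutator constructions of
\cite{BGH}. Here we must also control the effect of the shears on all other
orbits.

In section~\S\ref{seeds} we describe the annulus. In section~\S\ref{resol} we
carry out one replacement. In section~\S\ref{shears} we make infinitely many
of them smoothly, and in section~\S\ref{proofs} we prove theorems~A and~B.

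\section{Seeds and a flat annulus.}\label{seeds}

A \emph{flat surface} has, outside its cone points, charts $(u,s)$ with
transitions $z\mapsto\pm z+\text{const}$. A map is \emph{flat with expansion}
$\La$ if its derivative is $\pm\diag(\La,\La^{-1})$. If $\La>1$, the form
$Q_0=du^2-ds^2$ is increasing for it.

We use Moser's theorem~\cite{Mo} in the following way. An area preserving
diffeomorphism between collars of two discs of equal area extends to the
discs, and the extension can be prescribed on finitely many disjoint interior
discs. Cone points are allowed, since rescaling polar coordinates gives them
area preserving charts. The extension is then smooth off the cone points.

\begin{remark}\label{interp}
We compare forms at different points of an orbit by pulling them back to one
point. If indefinite forms $Q<Q'$ are given at the ends of a finite orbit
segment, then linear interpolation gives an increasing form along it. Indeed,
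a form lying between two indefinite forms is indefinite. For the same reason,
increasing forms with common values at the ends can be patched by a partition
of unity which is constant along the segments.
\end{remark}

\subsection{Seeds}
Consider the flat cone of angle $k\pi$, $k\in\{1,3\}$. Fix a stable separatrix
$\si^-$, and let $\si^+$ be the opposite separatrix, which is unstable. Along
them use the charts in which $\si^+=\{u>0,s=0\}$ and $\si^-=\{u=0,s>0\}$. The
sign $\e=\pm1$ below is the one given by lemma~\ref{charts}.

\begin{definition}
A \emph{seed} is an injective map $R:W\to V$ of the following kind. The disc
$V=\{|u|,|s|\le\rho\}$ lies in the cone, and $W\subset V$ is a disjoint union
$W_*\cup W_0\cup W_1\cup W_2$.
\begin{itemize}
\item On $W_*=\{|u|\le\rho/\La,\ |s|\le\rho\}$ the map $R$ is flat with
expansion $\La>1$ and preserves each separatrix.
\item $W_j\subset\inte V$ is a small rectangle around a point
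$(u_j,0)\in\si^+$. It is sent into $\inte V$, near $(0,s_j)\in\si^-$, by
\begin{equation}\label{exc}
(u,s)\longmapsto\big(\e\La_j(u-u_j),\ s_j+\e s/\La_j\big),\qquad\La_j>1 .
\end{equation}
\item Each of the triples $(\log_\La u_j)_j$ and $(-\log_\La s_j)_j$ consists
of distinct points of $\re/\Z$ in increasing cyclic order.
\end{itemize}
\end{definition}

Thus a seed is a prong with three homoclinic orbits. We let $R:\hW\to\hV$ be
given by the same formulas on slightly larger closed discs. A map
\emph{contains} a finite family of seeds if their discs $\hV$ are disjointly
embedded in its domain so that on each $\hW$ the map $R$ is the first return
to their union, with constant return time on each component. The embedded
discs $\hV$ are the \emph{bases}. The intermediate iterates of the components
of $\hW$ are the \emph{floors}. Bases and floors are pairwise disjoint.

For a flat map, it is enough to find for each periodic prong three homoclinic
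orbits from $\si^+$ to $\si^-$ with the required sign and cyclic order. One
then takes $\rho$ small and generic, and the $W_j$ much smaller.

\begin{lemma}\label{top}
The map $g$ of theorem~B contains a family of seeds, one at each singularity,
with bases in $U$.
\end{lemma}

\begin{proof}
Choose disjoint arcs $I_0^\pm,I_1^\pm,I_2^\pm$ in fundamental domains of
$\si^\pm$, in the required order. The branched double cover which orients the
foliations is connected, and long unstable segments become dense in it. Hence
for large $n$ the arc $g^n(I_j^+)$ crosses $I_j^-$ in both directions.
\end{proof}

\subsection{The annulus}
Let $H$ be a large constant and $\la=H^2$. In this section the constants in
$O(\cdot)$ do not depend on $H$.

Let $\Pi$ be the region of the $(u,s)$-plane between the line $u=0$ and the
broken line made of the segment from $(\la-1,1-\la)$ to $(\la+1,1+\la)$, the
downward ray from its first endpoint and the upward ray from its second. Take
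copies $\Pi_j$, $j\in\Z$, with marked points $a_j=(\la,1)$ and $b_j=(0,0)$.
Fold the segment of $\Pi_j$ by the half turn about its midpoint $a_j$. Glue
its two rays by translations to the two halves of the line $u=0$ of
$\Pi_{j+1}$. We obtain a flat surface $\tA$ with cone angles $\pi$ at the
$a_j$ and $3\pi$ at the $b_j$, and with a shift $T:\Pi_j\to\Pi_{j+1}$. We give
it the area form $du\wedge ds/\la$, and put $A=\tA/T^3$.

The segments $\gamma_j^+=[a_j,b_{j+1}]$ and $\gamma_j^-=[a_j,b_j]$ have
vectors $\pm(1,\la)$ and $\pm(\la,1)$. They cut $\tA$ into two \emph{sheets}.
The upper sheet is the plane region above a zigzag with steps $(\la,1)$,
$(1,\la)$. The lower sheet lies below a zigzag with steps $(\la,1)$,
$(-1,-\la)$. With origin at $a_0$, the reflections $(u,s)\mapsto(-s,-u)$ of
the upper sheet and $(u,s)\mapsto(s,u)$ of the lower one define an involution
$\iota$. It exchanges the two foliations and sends $\gamma_j^+$ to
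$\gamma_{-j}^-$.

In the coordinates $(u,s/\la)$ the segment $\gamma_j^+$ has vector $\pm(1,1)$,
and there is no other cone point within distance $20H$ of it. By the symmetry
$\iota$, the same holds for $\gamma_j^-$ in the coordinates $(u/\la,s)$. These
$20H$-neighbourhoods are determined by the vector and the two cone angles.
So there is a flat map $F$ with expansion $\la$ from the first onto the
second. It commutes with $T$, and
$$
F(a_j)=a_j,\qquad F(b_{j+1})=b_j .
$$
On $A$ it has three fixed 1-prongs and one orbit of 3-prongs of period three.
The return map at $b_j$ is the cube of $TF$, and $TF$ permutes cyclically the
three stable separatrices of $b_j$. So the return map preserves each of them.

For maps $z^\pm=(X^\pm,Y^\pm)$ to $\re^2$, write
$N_j^\pm(d)=\{|X^\pm-j\la|\le d,\ |Y^\pm|\le d\}$.

\begin{lemma}\label{charts}
For large $H$ there are a sign $\e$ and area preserving homeomorphisms $z^\pm$
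from neighbourhoods of the zigzag onto $\re\times[-6H,6H]$, smooth off the
cone points, with $z^\pm\circ T^3=z^\pm+(3\la,0)$ and the following
properties.
\begin{itemize}
\item[(a)] Outside the boxes $N_j^\pm(H/8)\supset\gamma_j^\pm$ we have
$$
dz^+=\pm\big(I+O(\tfrac1H)\big)(du,\ ds/\la),\qquad
dz^-=\pm\big(I+O(\tfrac1H)\big)(ds,\ -du/\la).
$$
There $z^+$ is within $O(1)$ of the map $z_0=(u+(j-1)\la,\ s/\la)$ on $\Pi_j$,
and $(-X^-,Y^-)$ is within $O(1)$ of $z_0\circ\iota$.
\item[(b)] $F$ maps $N_j^+(2H)$ onto $N_j^-(2H)$ by a quarter turn:
$$
X^-\circ F-j\la=-\e Y^+,\qquad Y^-\circ F=\e(X^+-j\la).
$$
\item[(c)] Where $|Y^+|\ge H/6$ we have $Y^-=Y^++O(1)$ and
$X^--X^+=\la|Y^+|+O(\la)$.
\item[(d)] On each of the two bands $4H\le|Y^+|\le5H$, the pair $(X^-,X^+)$ is
a coordinate system and $Y^+dX^+-Y^-dX^-=dS^0$ with $S^0$ invariant under $T$.
Its second derivatives satisfy $S^0_{++},S^0_{--}=O(1/H)$ and
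$\la|S^0_{+-}|=1+O(1/H)$.
\item[(e)] In the chart $z^+$ of $A$, the map $F$ is smooth at $b_0$ and $b_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Call \emph{near translation} an area preserving map $z\mapsto z+v(z)$ with
$\partial^iv=O(H^{-i})$ for $i\ge0$. On a rectangle with sides comparable to
$H$ it has a generating function $xY+\varsigma(x,Y)$ with
$\partial^i\varsigma=O(H^{1-i})$. So two near translations can be joined
across such a rectangle, by applying a cutoff to their generating functions.
Adding a constant $O(H)$ to one generating function adjusts by that amount the
area under the image of a curve which crosses the rectangle.

The map $z_0$ jumps by translations of size $O(1)$ across the glued rays. Join
its two determinations in the strips $|X-j\la|\le H/10$, $H/10\le|Y|\le8H$.
What remains is a disc around $\gamma_j^+$. Its area differs by $O(H)$ from
the area enclosed by the image of its boundary. Remove the difference as just
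explained and extend by Moser's theorem. This gives a $T$-equivariant chart
$z^+$.

The mirror chart $(-X^+\circ\iota,\ Y^+\circ\iota)$ satisfies what (a)
requires of $z^-$. Near $\gamma_j^-$ the formula in (b) defines another chart.
Outside the central box, both charts have the linear part $\pm(ds,-du/\la)$
and are centered at $a_j$ up to $O(1)$. So for one choice of $\e$ they differ
by a near translation. Use the second chart for $|X^--j\la|\le5H/2$ and the
first for $|X^--j\la|\ge3H$, and join them in between. This gives $z^-$, and
(a) and (b) hold.

In the plane coordinates of the upper sheet,
$X^+=\frac\la{\la+1}u+O(\la)$ and $Y^+=(s-u)/\la+O(1)$. On the lower sheet,
$X^+=\frac\la{\la-1}u+O(\la)$ and $Y^+=(s+u)/\la+O(1)$. Applying $\iota$ we
get (c). By (a), on the two bands
$$
dY^+=O(1/H)\,dX^+\pm\big(1+O(1/H)\big)\,dX^-/\la ,
$$
and symmetrically for $dY^-$. This gives (d) except for the invariance of
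$S^0$. The period of the closed form $Y^+dX^+-Y^-dX^-$ is $O(\la)$ by (c).
It is the same on both bands, because the charts preserve area. We cancel it
by adding to $Y^+$ a $\la$-periodic function of $X^+$, of size $O(1)$ and
slope $O(1/\la)$, which vanishes for $|X^+-j\la|\le10H$.

Finally we change $z^+$ near the points $b_j$, $T^3$-equivariantly, to get
(e), and change $z^-$ accordingly to keep (b).
\end{proof}

\begin{lemma}\label{standard}
The restriction of $F$ to $\bigcup_jN_j^+(H)\subset A$, with flat coordinates
$(u,s/\la)$, contains four seeds, at $a_0$, $a_1$, $a_2$ and $b_0$.
\end{lemma}

We fix them once and for all and call them the \emph{standard seeds}.

\begin{proof}
Call $|Y^+|$ the height. On each sheet, above height $H/6$, the boxes
$N^+_j(H)$ are strips along the stable direction and the $N_j^-(H)$ are strips
along the unstable direction. They have width about $2H$ and spacing about
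$\la$. So an unstable leaf running along $N_j^-(H)$ crosses the strips
$N^+_i(H)$ one after the other, at heights about $1$ apart.

Let a \emph{crossing} be an unstable segment which crosses a strip $N_i^+(H)$
at a height in $[H/4,H/2]$. By lemma~\ref{charts}(b), its image under $F$ runs
through $N_i^-(H)$ from $Y^-=-H$ to $Y^-=H$. This image therefore contains
crossings on both sheets, near any height in $[H/4,H/2]$ and in any prescribed
strip modulo $T^3$. By (c), $X^+$ decreases along an unstable leaf as the
height grows. Hence, if the image is oriented, its crossings on the two sheets
are traversed in opposite directions of $X^+$.

The stable separatrices of $a_j$ and $b_{j+1}$ are vertical rays of $\Pi_j$.
They run along the middle of $N_j^+(H)$. By the symmetry $\iota$, the unstable
separatrices run along the middle of the boxes $N^-_j(H)$.

Let $\si^\pm$ be opposite separatrices of one of the four points. Take a
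crossing $c_1\subset\si^+$, then a crossing $c_2\subset F(c_1)$, and then a
crossing in $F(c_2)$ which meets $\si^-$. This gives a homoclinic orbit, which
remains in the boxes. Changing the sheet of $c_2$ reverses its sign, so we can
arrange the sign $\e$. The heights at which the orbit leaves $\si^+$ and
reaches $\si^-$ can be prescribed independently in $[H/4,H/2]$, up to $O(1)$.
The distance to the prong is $\la$ times the height, up to $O(\la)$, and the
expansion at the prong is at least $\la>4$. So three increasing heights on
$\si^+$ and three decreasing heights on $\si^-$ give the required cyclic
order.
\end{proof}

\section{Resolution of a prong.}\label{resol}

From now on we only consider the standard seeds and those of lemma~\ref{top}.
For each of them fix an area preserving embedding of $\hV$ in the
$(x,y)$-plane, smooth off the vertex. For a standard seed we take it smooth
with respect to $z^+$. Fix an open square $\Om$ around the vertex with closure
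in $\inte(W_*\cap R(W_*))$. Fix a closed disc $\De$ around the vertex, with
$\De\cup R^{-1}(\De)\subset\Om$, whose boundary misses the three homoclinic
orbits. By Moser's theorem there is a smooth area preserving embedding
$R^0:\hW\to\hV$ equal to $R$ outside $\De$. We call it the \emph{filler}.
Nothing is assumed about its dynamics in $\De$.

\begin{proposition}\label{main}
There is $0<L<1/4$ with the following property. For each seed and each small
$\alpha>0$ there are an area preserving diffeomorphism $\Phi$, compactly
supported in $\Om$, and a form $Q$ on $\hV$, such that $R^1=R^0\circ\Phi$
satisfies:
\begin{itemize}
\item[(a)] $R^1$ contains the four standard seeds, with their fillers as
return maps. Their bases and floors lie in $\inte(W\cap R(W))$ and cover at
most half of the area of each component of $W$.
\item[(b)] Each base is embedded by an affine map $\vr_0$ with linear part
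$\diag(L,\alpha/L)$. There are more than $43$ floors over $\hW_*$. For
$1\le i\le43$ the map $\vr_i=(R^1)^i\circ\vr_0$ is affine on $\hW_*$. Its
linear part is $\sqrt\alpha$ times a quarter turn if $i=33,35,37,38,40,42$,
and $\sqrt\alpha\,I$ otherwise.
\item[(c)] The images of these maps $\vr_i$, which we call \emph{marked
discs}, lie in $\Om$. On each coordinate axis, the projection of a marked disc
is disjoint from that of every other base or floor.
\item[(d)] $Q=Q_0$ outside a compact subset of $\inte(W\cap R(W))$. Likewise,
on each standard seed, $\vr_0^*Q=\alpha Q_0$ outside a compact subset of its
own $\inte(W\cap R(W))$.
\item[(e)] $Q$ is increasing for $R^1$ at every point of $W$ outside the
\emph{core}, which is the union of the four sets $\vr_0(\Om)$ and of their
iterates before the return.
\end{itemize}
\end{proposition}

\begin{proof}
Put $r=\sqrt\alpha$. Now $H$ is fixed, and the constants in $O(r)$ may depend
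on all the choices made before $r$.

\step{Step 1. Coordinates and a first change of the form.}
Let $\ell=\log\La$. On $W_*$, $R$ is the time one map of the flow
$\dot u=\ell u$, $\dot s=-\ell s$, with energy $h=\ell us$. For small $c>0$
define $t^+=\ell^{-1}\log(u/c)$ near $\si^+$ and $t^-=-\ell^{-1}\log(s/c)$
near $\si^-$. In the coordinates $(t^\pm,h)$ the area is $dt^\pm\wedge dh$ and
$R$ adds $1$ to $t^\pm$. Choose $c$ so that $t^\pm\notin\Z$ on the homoclinic
orbits and $\inte\De$ contains $\{|u|,|s|\le c\La^{50}\}$. For a small $h_0>0$
let
$$
Z=\{|u|\le c,\ |s|\le c,\ |h|\le h_0\}.
$$

The $j$-th homoclinic orbit has a point with $t^+=t_j^+\in(1,2)$ and, $n_j$
steps later, a point with $t^-=t_j^-\in(-2,-1)$. Near the first point the map
$E_j=R^{n_j}$ has the form \eqref{exc}. From now on $u_j,s_j,\La_j$ refer to
$E_j$. We may assume $\La_j\ge2$.

Let $D_j$ be a small rectangle around $(u_j,0)$, and let $\chi_j$ be a cutoff
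function on $D_j$ equal to $1$ near that point. Choose
$\frac12=\nu_0<\nu_1<\dots<\nu_{n_j}=2$ with $\nu_3=1$. Define a form $Q^*$,
equal to $Q_0$ outside the sets $R^i(D_j)$, $0\le i\le n_j$, by
\begin{equation}\label{qstar}
(R^i)^*Q^*=(1-\chi_j)\,(R^i)^*Q_0+\chi_j\,(\nu_iP_u-\nu_i^{-1}P_s),
\qquad P_u=\La_j\,du^2,\quad P_s=\La_j^{-1}ds^2 .
\end{equation}
We have $Q^*\ge Q_0$ for $i=0$ and $Q^*\le Q_0$ for $i=n_j$. So $Q^*$ is still
increasing for $R$.

Put $w_j^+=\ell u_j\sqrt{\La_j}$ and $w_j^-=\ell s_j\sqrt{\La_j}$. At
$(u_j,0)$ we have $\frac12P_u-2P_s=\mu\,dt^2-dh^2/\mu$ with
$\mu=(w_j^+)^2/2$, and symmetrically at $(0,s_j)$. Hence for small $|h|$,
\begin{equation}\label{mu}
\begin{aligned}
Q^*&\ge\mu^+\,(dt^+)^2-dh^2/\mu^+ &&\text{if }\ 2\le t^+\le4,\\
Q^*&\le dh^2/\mu^--\mu^-\,(dt^-)^2 &&\text{if }-4\le t^-\le-2 .
\end{aligned}
\end{equation}
Here $\mu^\pm$ is a 1-periodic function of $t^\pm$. It equals $(w_j^\pm)^2/3$
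on a short interval around $t_j^\pm$, and a small positive constant elsewhere.

\step{Step 2. Stretching the annulus.}
If $k=1$ we first replace $z^\pm$ by $-z^\pm$ and $T$ by $T^{-1}$, and relabel
the boxes. This keeps lemma~\ref{charts}(b) and changes the sign of $X^--X^+$.

We define new charts of $\tA$ by
$$
t^\pm=\psi^\pm(X^\pm),\qquad h^\pm=r\,w^\pm(X^\pm)\,Y^\pm,
\qquad\text{where } w^\pm=r/(\psi^\pm)' .
$$
They multiply the area by $r^2$. The increasing diffeomorphisms $\psi^\pm$ are
to satisfy $\psi^\pm(X+3\la)=\psi^\pm(X)+1$, $\psi^\pm(0)=t_0^\pm$ and
$\psi^\pm(j\la)\equiv t_j^\pm$ modulo $1$. This is possible because of the
cyclic order in the definition of a seed. For $|X^\pm-j\la|\le\la/10$ we
prescribe them, modulo $1$, by
$$
u-u_j=r\La_j^{-1/2}(X^+-j\la)\quad\text{on }\si^+,\qquad
s-s_j=-r\La_j^{-1/2}(X^--j\la)\quad\text{on }\si^- .
$$
There $w^\pm=w_j^\pm+O(r)$, and the remaining coordinates are
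$s=r\La_j^{1/2}Y^+$ and $u=r\La_j^{1/2}Y^-$, respectively. Comparing
\eqref{exc} with lemma~\ref{charts}(b), we see that
\begin{equation}\label{match}
\text{the new charts identify } F|_{N_j^+(2H)} \text{ with } E_j .
\end{equation}

To extend $\psi^\pm$, fix a bump function $0\le\xi\le1$, equal to $1$ on
$[-\frac15,\frac15]$ and positive exactly on $(-\frac25,\frac25)$. Take
$$
w^\pm(X)=\sum_jw_j^\pm\,\xi(X/\la-j)+r\,\omega^\pm(X),
$$
where $\omega^\pm$ is bounded in $C^1$ uniformly in $r$, and is bounded below
by a positive constant off the intervals $|X-j\la|<\la/5$. Its values between
the bumps are chosen so that $\int r/w^\pm$ has the required value from $j\la$
to $(j+1)\la$. By dominated convergence, $\psi^\pm$ collapses the support of
the $j$-th bump to $t_j^\pm$ as $r\to0$. Since $H$ is large, for small $r$ and
both signs we get
\begin{equation}\label{w}
w^2\le4\mu,\qquad (w'\,Y)^2\le\mu/100\qquad\text{for }|Y|\le6H .
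\end{equation}

\step{Step 3. The ends of the annulus.}
Let $\tau=t^--t^+$. By lemma~\ref{charts}(c), $|\tau|=|Y^+|/3+O(1)$ on the two
bands of lemma~\ref{charts}(d), with an absolute constant. There $\tau$ is
negative if $k=1$ and positive if $k=3$. So each band contains the region
$\tau_1\le|\tau|\le\tau_1+3$, where $\tau_1=3H/2$. In the coordinates
$(t^-,t^+)$ we have $h^+dt^+-h^-dt^-=dS$ with $S=r^2S^0$, and
$$
S_{\pm\pm}=w^\pm\big(\pm(w^\pm)'Y^\pm+w^\pm S^0_{\pm\pm}\big),\qquad
S_{+-}=w^+w^-S^0_{+-}\ne0 .
$$

We cut $\tA$ at the two curves $|\tau|=\tau_1+3$ and call $\tau_*$ the value
of $\tau$ on them. On each end we redefine $h^\pm=\pm\partial\tS/\partial
t^\pm$ by means of
$$
\tS=\chi(\tau)\,S-r\,G(\tau).
$$
Here $0\le\chi\le1$, with $\chi=1$ for $|\tau|\le\tau_1+1$ and $\chi=0$ for
$|\tau|\ge\tau_1+2$. The function $G$ vanishes for $|\tau|\le\tau_1$, and
beyond that $G''$ has the sign of $S_{+-}$. Since $S$ and $dS$ are $O(r)$,
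$$
\tS_{+-}=\chi\,S_{+-}+r\,G''+O(r).
$$
The last term does not depend on $G$ and vanishes where $\chi$ is locally
constant. Taking $|G''|$ large on the support of $\chi'$, we get
$\tS_{+-}\neq0$. Near the boundary $h^+=h^-=rG'(\tau)$, and there we require
$$
|G'|=h_*\,e^{-\ell(\tau-\tau_*)}\quad\text{if }k=1,\qquad
|G'|=h_*\,\big(2-e^{-\ell(\tau-\tau_*)}\big)\quad\text{if }k=3 .
$$
The large constant $h_*$ is chosen in a fixed compact interval so that
$$
\delta:=rh_*=\ell c^2e^{-\ell(\tau_*+N)}
$$
for an integer $N=O(|\log r|)$. The functions $G$ are bounded in $C^2$
independently of $r$.

Call $\tA_r$ the resulting strip. Since $\tS_{+-}\ne0$, each map
$(t^\pm,h^\pm)$ is a homeomorphism of $\tA_r$ onto $\re\times[-\delta,\delta]$,
and the two induce the same area form. By \eqref{w} and
lemma~\ref{charts}(d), on the two ends
\begin{equation}\label{ends}
|\tS_{\pm\pm}|\le\tfrac14\mu^\pm,\qquad|\tS_{+-}|\le\tfrac14\sqrt{\mu^+\mu^-}.
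\end{equation}
We now add $N$ to $t^-$, and call $\{t^-\ge0,\ t^+\le0\}\subset\tA_r$ the
\emph{channel}.

\step{Step 4. Surgery.}
Cut $Z$ along $\si^-\cup\si^+$ into two halves. Write $m=\ell us$ for the old
energy on them.

If $k=1$, each half is a quadrant. Remove from it the part $|m|<\delta$, and
put $\kappa(m)=m$.

If $k=3$, each half consists of three quadrants, which we regard as three
quadrants of an ordinary linear saddle. Add to it the part $|m|\le\delta$,
$|u|,|s|\le c$ of the fourth quadrant. Choose $\kappa(m)=m+O(r)$ in $C^2$,
equal to $m$ near $|m|=h_0$ and to $m\pm2\delta$ for $|m|\le h_0/2$. The sign
is that of $m$ on the two quadrants adjacent to the cut.

In both cases give the halves the linear flow and the area form
$\kappa'(m)\,du\wedge ds$, so that the energy is $h=\kappa(m)$. Along $\si^-$
and $\si^+$ they carry exactly the energies $\delta\le|h|\le h_0$. Near
$|h|=\delta$ their crossing time is $\ell^{-1}\log(\ell c^2/|m|)$, where
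$|m|=|h|$ if $k=1$ and $|m|=2\delta-|h|$ if $k=3$. By the choice of $G$ and
$N$, this function continues smoothly as $t^--t^+$ on the channel. So we can
insert the channel between the halves. We glue the resulting disc to
$\hV\setminus Z$ by matching time and energy.

The area of the new disc differs from that of $Z$ by $O(r|\log r|)$. The area
of a quadrant is the integral of its crossing time against $d\kappa$, and this
time is not constant. So we can remove the difference by a $C^2$ small change
of $\kappa$ in one quadrant, inside $h_0/2<|m|<h_0$.

On the new surface let $R'$ be given by $R$ away from $Z$, by the time one map
on the orbits through the halves, and by $T^3$ on the orbits through the
channel. It is an area preserving homeomorphism onto its image. Identify
$N_j^+(2H)\subset A$ with its copy near $t^+=t_j^++3$. By \eqref{match}, the
first return of $R'$ to these three boxes is $F$ at every point whose
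$F$-image lies in one of them. Hence $R'$ contains the four standard seeds,
with area multiplied by $\alpha$. It is smooth off their four periodic orbits.

\step{Step 5. The form.}
On each half use $du^2-ds^2$. As $r\to0$ the gluing maps tend to the identity
in $C^1$. So this form can be patched with $Q^*$ near the boundary of $Z$, and
the result is increasing along all orbits through the halves, including the
saddles. It extends to the orbits of the channel close to $|h|=\delta$.

On $N_j^+(2H)\subset D_j$ we have $P_u=r^2(dX^+)^2$ and $P_s=r^2(dY^+)^2$. For
the rest of this step $(u,s)$ denote the flat coordinates of $\tA$. In
\eqref{qstar} replace $P_u$ and $P_s$ by $r^2du^2$ and $r^2ds^2/\la^2$ on
$N_j^+(H)$, and by convex combinations of the two choices on the rest of
$N_j^+(2H)$. By lemma~\ref{charts}(a) the form remains increasing from $D_j$
to $E_j(D_j)$, off the singular orbits.

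Take a regular orbit through the channel, that is, a regular point of
$\tA_r/T^3$. Let $Q^-$ and $Q^+$ be the values of the form at points of this
orbit with $t^-\in(-4,-2)$ and $t^+\in(2,4)$. We claim that
\begin{equation}\label{claim}
Q^-<Q^+ .
\end{equation}

Suppose first that the point is not in one of the ends modified in step~3. If
it is outside the boxes $N_j^+(2H)$, then \eqref{mu} and \eqref{w} give
$$
r^{-2}Q^+\ \ge\ \frac\mu{w^2}\,dX^2-\frac1\mu\,(w\,dY+w'Y\,dX)^2
\ \ge\ \tfrac15\,dX^2-8\,dY^2,
$$
where we omit the index $+$. If it is inside a box, then
$Q^+\ge\frac12P_u-2P_s$. In both cases lemma~\ref{charts}(a) yields
$$
r^{-2}Q^+\ \ge\ \tfrac16\,du^2-9\,ds^2/\la^2 .
$$
In the same way, using \eqref{match} and $Q^-\le2P_u-\frac12P_s$ in the boxes
$N_j^-(2H)$,
$$
r^{-2}Q^-\ \le\ 9\,du^2/\la^2-\tfrac16\,ds^2 .
$$
These two inequalities imply \eqref{claim}.

The ends do not meet the boxes. Put $B=\mu^+(dt^+)^2+\mu^-(dt^-)^2$ there. By
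\eqref{ends} we have $(dh^\pm)^2/\mu^\pm\le B/8$. Then \eqref{mu} gives
$Q^+-Q^-\ge3B/4>0$. This proves the claim.

By remark~\ref{interp} we can now define the form between the two chosen
points, locally on $\tA_r/T^3$, and patch these definitions with each other
and with the one given near $|h|=\delta$. We obtain a form $Q$ which is
increasing for $R'$ off the singular orbits. It was not changed by this
patching at $t^+\ge4$. Since $\nu_3=1$, it equals $\alpha Q_0$ on the four
bases.

\step{Step 6. Placing the floors.}
There are $O(|\log r|)$ bases and floors, each of area $O(r^2)$. Outside the
channel they lie within $O(r)$ of the three homoclinic orbits. So each of them
is either inside or outside the disc $\De'$ obtained from $\De$ by the
surgery. The bases are inside. So are the first $43$ floors and the last floor
over each $\hW_*$.

At the singular points, give the floors the smooth structure transported
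forwards from the base. Outside $\De'$ this is the original smooth structure;
for the orbit of $b_0$ this follows from lemma~\ref{charts}(e).

Independently of $r$, choose a small square in $\De$ whose projections avoid
those of the finitely many homoclinic points in $\hV\setminus\De$. If $L$ is
small, then for all small $r$ this square contains affine copies of the bases
with linear part $\diag(L,\alpha/L)$, and copies of all the floors in $\De'$
under similarities of ratio $r$, all with disjoint projections. By Moser's
theorem there is an area preserving diffeomorphism $\De'\to\De$, equal to the
identity near the boundary, which puts the bases and floors in these
positions. We choose the similarities as in (b).

Now $R'$ fails to be smooth only on the last floor over each $\hW_*$. There we
change it so that the return map becomes the filler. This gives $R^1$. It
equals $R$ outside $\De\cup R^{-1}(\De)$, so $R^1=R^0\circ\Phi$ as required.
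Finally multiply $Q$ by a cutoff function which vanishes near the singular
orbits and equals $1$ outside a very small neighbourhood of them. Then $Q$ is
continuous, and (a)--(e) hold.
\end{proof}

\begin{remark}\label{calabi}
For an area preserving diffeomorphism compactly supported in $\Om$, let $\Cal$
be its Calabi invariant, the space-time integral of a compactly supported
Hamiltonian generating it. Fix a flow $\zeta^c$ supported in $\Om$ with
$\Cal\zeta^c=c$. In the last step we may use $R^0\circ\zeta^c$ as the filler
of any standard seed. This changes $R^1$ only in the core, so (a)--(e) still
hold. It adds $\alpha^2c$ to $\Cal\Phi$.
\end{remark}

\section{Products of shears.}\label{shears}

\subsection{An approximation lemma}
For a compactly supported function $a$ of one variable, let
$$
\sv_a(x,y)=(x,\ y+a'(x)),\qquad\sh_a(x,y)=(x+a'(y),\ y).
$$
An \emph{elementary map} is a product
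$\sh_{a_5}\sv_{a_4}\sh_{a_3}\sv_{a_2}\sh_{a_1}$ with $a_1+a_3+a_5=0$ and
$a_2+a_4=0$. After a translation we write $\Om=I\times I$. If the $a_i$ are
$C^1$ small and supported in a fixed compact subset of $I$, then the
elementary map is compactly supported in $\Om$.

\begin{lemma}\label{product}
Consider a $C^\infty$ bounded family of Hamiltonians $G_t(x,y)$, $0\le t\le1$,
supported in a fixed compact subset of $\Om$, with $\int G_t=0$ for all $t$.
For all $p,q$ there is $C$ such that, for every large $N$, each time one map
is within $CN^{-p}$ in $C^q$ of a product of at most $CN^2$ elementary maps.
The functions defining these maps are supported in a fixed compact subset of
$I$ and have $C^{q+1}$ norm at most $CN^{-1/4}$.
\end{lemma}

\begin{proof}
Write $G_t$ as the divergence of a compactly supported vector field. Expand
its components in Fourier series and multiply by a product of cutoff
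functions. We get $G_t=\sum_iG_{i,t}$, where each term has the form
$a(x)b'(y)$ or $a'(x)b(y)$ and the series converges rapidly in every $C^k$
norm. We may take the factors $a,b$ uniformly bounded in any fixed $C^k$.
Keeping only $N$ terms produces an error $O(N^{-p})$.

Divide $[0,1]$ into $N$ steps. Apply Suzuki's product formula~\cite{Su} to
$\partial_t$ and the $N$ Hamiltonian fields on $\re\times\Om$. It approximates
the flow of a sum of vector fields for time $1/N$, to any prescribed order in
$1/N$, by a product of flows of the summands for times $O(1/N)$. The number of
occurrences of each summand depends only on the order, and the error is
controlled by the sum of the norms of the summands. So, up to $O(N^{-p})$, our
map is a product of $O(N^2)$ flows of Hamiltonians $a(x)b'(y)$ or $a'(x)b(y)$
for times $0\le\tau\le C/N$. All partial products are bounded in $C^{q+1}$.
It is enough to approximate each factor up to $O(N^{-p-2})$.

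Choose compactly supported functions $a_0(x),b_0(y),a_1(x),b_1(y)$ on $I$ with
$a_0''=1$ on the support of $a$, $b_0'=1$ on that of $b$, $a_1'=-a$ on that of
$a_0$, and $b_1'=b$ on that of $b_0$. For the Poisson bracket,
$$
\{\{\{a_0,b_0\},b_1\},a_1\}=\{a_0''\,b,\ a_1\}=a(x)\,b'(y).
$$
The free nilpotent Lie group of any given step on four generators is generated
by their one parameter subgroups. So the exponential of this triple bracket is
a fixed word in those subgroups, in which the total time of each generator is
zero. Substitute the flows of $\tau^{1/4}a_0,\dots,\tau^{1/4}b_1$. We get a
product of boundedly many shears of size $O(N^{-1/4})$ which approximates our
factor to any prescribed order. The functions of its vertical shears add up to
zero, and so do those of its horizontal shears. The identity
$$
\sh_b\,\sv_a\sh_c=\sv_a\sh_{b+c}\circ\big(\sh_{-b-c}\,\sv_{-a}\,\sh_b\,\sv_a\,\sh_c\big)
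$$
shows by induction that such a word is a product of boundedly many elementary
maps. The case $a'(x)b(y)$ is symmetric.
\end{proof}

\subsection{Infinitely many resolutions}
The seeds of lemma~\ref{top} have \emph{level} $0$. Given scales
$\alpha_1,\alpha_2,\dots$, apply proposition~\ref{main} with scale $\alpha_n$
to each seed of level $n-1$. The four seeds so obtained are its
\emph{children} and have level $n$. Composing the maps $\vr_0$, we embed each
seed of level $n$ in the plane of its ancestor of level $0$, and so in $M$. We
call this embedding its \emph{chart}. Its linear part is
$\diag(L^n,A_n/L^n)$, where $A_n=\alpha_1\cdots\alpha_n$. The planes of the
seeds of level $0$ define the smooth structure of $M$ at the singularities.

Each application of proposition~\ref{main} has a \emph{margin} $\eta>0$.
It is so small that (e), and the inclusions in (a) and (d), remain true for
$R^1\circ e$ whenever the diffeomorphism $e$ is $\eta$-close to the identity
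in $C^1$ outside the core. We also take $\eta$ much smaller than the distances
from $\partial W$ to $\Om$ and to $\partial\hW$. It depends only on the type
of the seed and on the scale, and not on the fillers of remark~\ref{calabi}.

\begin{proposition}\label{smooth}
The scales and fillers can be chosen so that there is a $C^\infty$ area
preserving diffeomorphism $f$ of $M$, equal to $g$ outside $U$, with the
following property. In the chart of each seed of level $n$, the first return
of $f$ to the charts of level $n$ is given on $W$ by $R^1\circ e$, where $e$
is within the margin outside the core. If $n\ge1$, the intermediate returns to
the chart of the parent lie in the floors. For points near $\partial W$ they
avoid the core of the parent.
\end{proposition}

\begin{proof}
\step{Step 1. Scales and fillers.}
Fix a decreasing sequence of admissible scales $\bar\alpha_q\le L^{4q+20}$,
$q\ge0$. Put $\alpha_n=\bar\alpha_q$ for $n_q\le n<n_{q+1}$, where $n_0=1$ and
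the integers $n_q\ge2n_{q-1}$ will grow fast. For such $n$ and $q\ge1$,
\begin{equation}\label{An}
\bar\alpha_q^{\,n}\le A_n\le L^{(2q+8)n}.
\end{equation}

For a seed $\cS$ of level $n$, let $\Phi_\cS$ be the map given by
proposition~\ref{main}. Solve by iteration the equations
$$
c(\cS)=\Cal\Phi_\cS+\alpha_{n+1}^2\sum_{\cS'\text{ child of }\cS}c(\cS').
$$
If the $n_q$ grow fast enough, the resulting series converge. Moreover, for
$n<n_{q+1}$ the numbers $c(\cS)$ and $c(\cS')$ are then bounded by a constant
which depends on $q$ but not on the choice of the $n_i$. Give $\cS$ the filler
$R^0\circ\zeta^{c(\cS)}$. From now on $R^0$, $R^1$ and
$\Phi_\cS=(R^0)^{-1}R^1$ refer to these fillers. By remark~\ref{calabi},
$\Cal\Phi_\cS=0$.

The group of compactly supported area preserving diffeomorphisms of a square
is connected. Take an isotopy $\Phi_t$ to $\Phi_\cS$ and replace it by
$\zeta^{-\Cal\Phi_t}\Phi_t$. Its Hamiltonian has zero mean at all times. For
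$n<n_{q+1}$ these Hamiltonians can be taken in a bounded family which is
independent of the $n_i$. So lemma~\ref{product} applies to them.

\step{Step 2. From a seed to its child.}
Suppose that the return map of a seed is $R^1\circ e$, and fix a child. Assume
that $e$ is the identity on the unmarked floors, and that it acts on the
marked discs of the child as $\vr_ie_i\vr_i^{-1}$, $0\le i\le43$. Assume also
that each $e_i$ is very close to the identity outside $\Om$. Then the orbits
of $W$ stay in the floors of $\hW$, and those which start near $\partial W$
avoid the core. The return map of the child is
\begin{equation}\label{transfer}
R^0\circ e_{43}\circ\cdots\circ e_1\circ e_0\quad\text{on }W_*,\qquad
R\circ e_0\quad\text{on }W_0,W_1,W_2 .
\end{equation}

Let $f_0$ be equal to $R^1$ on the discs $W_*$ of level $0$, and to $g$
elsewhere. We shall construct diffeomorphisms $k_n$, $n\ge1$, with disjoint
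supports, and put $f=f_0\circ\prod_nk_n$. The purpose of $k_n$ is to make
$e_{43}=\Phi_\cS$ for every seed $\cS$ of level $n$.

\step{Step 3. Definition of $k_n$.}
Choose a decreasing sequence $0<\theta_q<1/2$ with
$\bar\alpha_q^{\theta_q}\ge L$. For $n_q\le n<n_{q+1}$, $q\ge1$, put
$$
m=m(n)=\lceil(1-\theta_q)n\rceil,\qquad J=\lfloor(n-m-2)/2\rfloor .
$$
Note that $m(n)$ is non-decreasing and $m(n+2)>m(n)$.

Fix a seed $\cS'$ of level $m+1$. It has at most $16^{J+1}$ descendants $\cS$
of level $n$. So we can assign to them disjoint sets of $2^{J-4}$ words
$\mathbf i=(i_1,\dots,i_J)\in\{1,\dots,32\}^J$ each. For a word assigned to
$\cS$, let
\begin{equation}\label{address}
\psi_{\mathbf i}=(\vr_{i_1}\cdots\vr_{i_J})\,(\vr_{i_1}\cdots\vr_{i_J})\,[\vr_1]\,\vr_{43}.
\end{equation}
The factors are the maps of the successive generations from $\cS'$ to $\cS$,
and $[\vr_1]$ is present only if $n-m$ is odd. The reason for writing the word
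twice will appear in step~4. The maps $\psi_{\mathbf i}$ are homotheties, all
of the same ratio, into the plane of $\cS'$. By proposition~\ref{main}(c), the
squares $\psi_{\mathbf i}(\Om)=I_{\mathbf i}\times I'_{\mathbf i}$ have
disjoint projections.

Apply lemma~\ref{product} to $\Phi_\cS$, with $p=p(q)$ to be chosen and with
the largest $N$ such that $CN^2\le2^{J-4}$. We obtain
$$
\Phi_\cS=\Big(\prod_{\mathbf i}C_{\mathbf i}\Big)\circ\varrho_\cS,\qquad
\|\varrho_\cS-\mathrm{id}\|_{C^q}=O(N^{-p}).
$$
The elementary maps $C_{\mathbf i}$, some of which may be the identity, are
indexed by the words of $\cS$. They are applied in the lexicographic order of
$(i_J,\dots,i_1)$. The remainder $\varrho_\cS$ is supported in $\Om$.

For $l=1,\dots,5$, conjugate the $l$-th shear of $C_{\mathbf i}$ by
$\psi_{\mathbf i}$, and multiply these over all $\mathbf i$ and all the
descendants $\cS$. We get five shears $\Sigma_1,\dots,\Sigma_5$ in the plane
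of $\cS'$. Conjugate $\Sigma_l$ by $\vr_{32+l}$ if $n$ is even and by
$\vr_{37+l}$ if $n$ is odd. Thanks to the quarter turns in
proposition~\ref{main}(b), all five become vertical shears in the plane of the
parent of $\cS'$. Carry them to level $0$ by the chart of this parent.

Doing this for all $\cS'$, we obtain one vertical shear in each plane of
level~$0$. Multiply its Hamiltonian by a fixed cutoff function of $y$, equal
to $1$ near the marked discs, so that its support lies in $\Om$. The
diffeomorphism $k_n$ is the time one map of this Hamiltonian, composed with
the maps $\vr_{43}\varrho_\cS\vr_{43}^{-1}$ in the charts of the parents of
the seeds $\cS$. For $n<n_1$ we use no shears and take
$\varrho_\cS=\Phi_\cS$.

\step{Step 4. The effect of $k_n$ at each level.}
Each factor of $k_n$ is supported in the vertical strip through a set
$\psi(\Om)$, where $\psi$ is a composition of $n$ maps $\vr_i$ in which
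$\vr_{43}$ occurs at the end and nowhere else. No such composition is an
initial part of another one, even for different $n$. So by
proposition~\ref{main}(c) different compositions give disjoint strips. The
same holds in the plane of every seed. In particular the $k_n$ have disjoint
supports. We follow the contribution of $k_n$ to $e$ from level to level,
using \eqref{transfer}.

The remainders are passed on through the bases. At each level below $n$ they
are supported in the core, and at level $n-1$ they act first.

At the levels $1\le j\le m$ the rest of $k_n$ is a vertical shear. At level
$m+1$ it becomes $\Sigma_5\cdots\Sigma_1$. If two values of $n$ have the same
$m$, they use two consecutive groups of five floors, so their products are not
interleaved. A point whose $x$-coordinate is in no $I_{\mathbf i}$ is moved
only by the horizontal shears, which cancel, and similarly for $y$. Hence
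$\Sigma_5\cdots\Sigma_1$ is a product of maps with disjoint supports in the
rectangles
$$
I_{\mathbf i}\times I'_{\mathbf j}.
$$
Each of these maps is $O(N^{-1/4})$-close to the identity in $C^1$. For
$\mathbf i=\mathbf j$ it is $\psi_{\mathbf i}C_{\mathbf i}\psi_{\mathbf i}^{-1}$.

Pass to the next level. If $\psi_{\mathbf i}$ and $\psi_{\mathbf j}$ begin
with different maps, the rectangle meets no base or floor, by
proposition~\ref{main}(c). It then has no further effect. If they begin with
the same map, the rectangle lies in the core. It reappears in the plane of the
child, with that first map deleted from both addresses. During the first $J$
such passages, distinct addresses remain distinct, because they still contain
the second copy of the word in \eqref{address}. So the rectangles remain
disjoint and the small maps do not accumulate. After $J$ passages only the
squares with $\mathbf i=\mathbf j$ are left. From then on everything is
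supported in the core, and \eqref{transfer} composes the maps $C_{\mathbf i}$
in the prescribed order. At level $n$ we get
$$
e_{43}=\Big(\prod_{\mathbf i}C_{\mathbf i}\Big)\circ\varrho_\cS=\Phi_\cS .
$$

The factor $e_{43}$ is the last one to act in \eqref{transfer}, and
$R^0\circ\Phi_\cS=R^1$. By induction on $j$, the return map of
$f_0k_1\cdots k_{n'}$ at level $j\le n'$ is therefore $R^1\circ e$, where $e$
is the product of the contributions of $k_{j+1},\dots,k_{n'}$. These have
disjoint supports. Outside the core, each of them is a shear or a disjoint
union of the small maps above.

\step{Step 5. Estimates.}
Let $n_q\le n<n_{q+1}$, $q\ge1$. The constants now depend on $q$. Note that
$N\ge C^{-1}2^{\theta_qn/4}$.

Passing from level $j+1$ to level $j<m$ multiplies the slope of a vertical
shear by $\alpha_{j+1}/L^2\le1$. So at each level $1\le j<n$, the contribution
of $k_n$ is $O(N^{-1/4})$-close to the identity in $C^1$ outside the core.

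At level $0$ the shear is a sum of terms with disjoint supports, with
Hamiltonians
$$
\pm A_n\,a\big(\pm(x-x_0)/d\big),\qquad d=L^m\sqrt{A_n/A_m}\ge L^{2n},\qquad
\|a\|_{C^{q+1}}\le1 .
$$
By \eqref{An} their $C^{q+1}$ norm is $O(L^{6n})$. The remainders are
conjugated by affine contractions whose inverses have norm at most
$A_n^{-1}$. Their $C^q$ distance to the identity is thus
$O(\bar\alpha_q^{-qn}N^{-p})$, which is $O(4^{-n})$ if $p(q)$ is large.

So for $n_q$ large we have $\|k_n-\mathrm{id}\|_{C^q}\le2^{-n}$, and the
contribution of $k_n$ is far smaller than the margins of all the levels up to
$n$. These margins involve only the scales $\bar\alpha_0,\dots,\bar\alpha_{q+1}$.
The product $\prod k_n$ then converges in $C^\infty$, and the description in
step~4 passes to the limit.
\end{proof}

\section{Proof of theorems A and B.}\label{proofs}

\noindent{\bf Proof of theorem B:}

Let $f$ be given by proposition~\ref{smooth}. The \emph{tower} of a seed is
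the union of the $f$-iterates of its set $W$ before the return. Let $K_n$ be
the union of the discs $\hV$ and the towers of all the seeds of level $n$. It
is a finite disjoint union of closed discs. By proposition~\ref{main}(a),
$$
K_{n+1}\cup f(K_{n+1})\cup f^{-1}(K_{n+1})\subset K_n,\qquad
\operatorname{area}(K_{n+1})\le\tfrac12\operatorname{area}(K_n).
$$
So $K=\bigcap_nK_n$ is compact, invariant and has zero area. Its complement is
the increasing union of the connected sets $M\setminus K_n$. An orbit in $K$
visits the charts of level $n$, and consecutive visits are at least $2^n$
steps apart. Hence $K$ has no periodic points.

We construct forms $Q^{(n)}$ by induction. In each chart of level $n$,
$Q^{(n)}$ will be $A_n$ times the form of proposition~\ref{main}. It will be
increasing for $f$ except on the part of the towers of level $n$ which lies
over the cores. We start with $Q^{(-1)}=Q_0$, which is increasing for $f$
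outside the squares $\Om$ of level~$0$, and we put $A_0=1$.

Suppose that $Q^{(n-1)}$ is given, and replace it in each chart of level $n$
by $A_nQ$. By proposition~\ref{main}(d), this only changes it on a compact
subset of $\inte(W\cap R(W))$. By proposition~\ref{smooth}, the orbit segments
which start near $\partial W$ avoid the exceptional set of $Q^{(n-1)}$. So
$Q^{(n-1)}$ is increasing along them, and its values at their ends have not
changed. Moreover, that exceptional set lies inside the towers of level $n$.

Along each orbit segment of the tower, interpolate linearly between the new
values at its ends. Patch this with $Q^{(n-1)}$ by a cutoff function of the
initial point, which equals $0$ near $\partial W$ and $1$ outside a thin
collar of $\partial W$. Since $Q$ is increasing for the return map
$R^1\circ e$ outside the core, remark~\ref{interp} shows that the resulting
form $Q^{(n)}$ has the required property.

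The forms $Q^{(n)}$ and $Q^{(n-1)}$ agree outside $K_n$, and $Q^{(n)}$ is
increasing outside $K_n$. So near each point of $M\setminus K$ the sequence is
eventually constant, and its limit is increasing on all of $M\setminus K$.
\qed

\medskip

For the ergodic properties we use the following case of the criterion of
\cite[\S\S2, 4]{KB}.

\begin{KB}
Let $f$ be a $C^2$ area preserving diffeomorphism of a closed surface and let
$O$ be a connected open set. Let $Q$ be a bounded continuous field of
indefinite quadratic forms on $O$. Suppose that for some $c>0$,
$$
Q(df^nv)-Q(v)\ \ge\ c\,\big(|v|^2+|df^nv|^2\big)
$$
whenever $n\ge1$, $v\in T_xM$ and $x,f^n(x)\in O$. Then the Lyapunov exponents
are non-zero almost everywhere in $O$, and $O$ is contained modulo $0$ in one
ergodic component.
\end{KB}

In the language of \cite{KB}, the function $\operatorname{sign}(Q)\sqrt{|Q|}$
is a continuous infinitesimal eventually uniform Lyapunov function over $O$.

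\medskip
\noindent{\bf Proof of theorem A:}

The matrix $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ induces
a pseudo-Anosov map of $S^2=(\re^2/\Z^2)/\pm I$ with four fixed 1-prongs. A
surface of genus at least two has a pseudo-Anosov map all of whose
singularities are 3-prongs~\cite{MS}, and a power of it preserves each
separatrix. On the torus a linear Anosov map satisfies (i)--(iii). So it is
enough to check these properties for the map $f$ of theorem~B. Let $Q$ be its
form.

A periodic point $x$, of period $n$, is not in $K$. So $Q(df^nv)>Q(v)$ for all
$v\ne0$ in $T_xM$. The same holds for the hermitian extension of $Q$, hence
$d_xf^n$ has no eigenvalue of modulus one. This proves (i).

Let $x\in W^s(p)\cap W^u(q)$. Since $K$ is closed, invariant and does not
contain $p$ or $q$, the closure of the orbit of $x$ misses $K$. If $v\ne0$
were tangent to both manifolds, then $Q(df^nv)$ would tend to $0$ as
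$n\to+\infty$ and as $n\to-\infty$. But this sequence is strictly increasing.
This proves (ii).

Let $O$ be a connected open set with compact closure in $M\setminus K$. The
first and the last step of an orbit segment from $O$ to $O$ give the
inequality in the Katok-Burns theorem, and the other steps only increase $Q$.
So the theorem applies on $O$ to every positive power of $f$. Such sets $O$
exhaust $M\setminus K$, which has full area. Therefore all these powers are
ergodic, with non-zero exponents. By Pesin's theorem~\cite{Pe}, such a
diffeomorphism is Bernoulli. This proves (iii).

Since the area has full support, $f$ is topologically mixing. Its periodic
points are dense because, by Katok~\cite{Ka2}, their closure contains the
support of any hyperbolic measure.
\qed

\end{document}
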